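\documentclass[10pt,reqno]{amsart}
\usepackage[top=30truemm,bottom=30truemm,left=25truemm,right=25truemm]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\Cu}{\mathcal{S}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\Pm}{\mathcal{P}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Ly}{\mathcal{L}}
\newcommand{\Wd}{\mathfrak{H}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\tEY}{\widetilde{\mathcal{E}}^{Y}}
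\newcommand{\zm}{\zeta^{\mathfrak{m}}}
\newcommand{\am}{a^{\mathfrak{m}}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\ceq}{\coloneqq}

\numberwithin{equation}{section}

\begin{document}

\title{On the Galois Theory of Multiple Eisenstein Series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\E$ be the algebra of multiple Eisenstein series, and let $\R$ be the subalgebra spanned by the homogeneous elements whose normalized Fourier coefficients are rational. We prove that $\E$ is a polynomial ring over $\R$ in explicit series with entries $2$ and $3$. The differential Galois group of $\E$ over $\R$ is the unipotent motivic Galois group of mixed Tate motives over $\ZZ$, that is, the Grothendieck--Teichm\"uller group $\mathrm{GRT}_1$. The quotient of $\E$ by the cuspidal elements of $\R$ is the algebra of motivic multiple zeta values. Hence, in all depths, the motivic relations among multiple zeta values are exactly those which come from cusp forms in this wider sense. These results answer a question of Yu, and the polynomial structure extends to Kina's ring of Yu transformation forms.
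\end{abstract}

\maketitle

\section{Introduction and Definitions}

For $\tau$ in the upper half-plane $\HH$, write $m\tau+n\prec m'\tau+n'$ if $m<m'$, or if $m=m'$ and $n<n'$. By an index we mean a tuple $\kk=(k_1,\dots,k_r)$ of integers $k_j\ge2$. Its weight is $\wt(\kk)=k_1+\cdots+k_r$, and it is admissible if $k_r\ge3$. The multiple Eisenstein series attached to $\kk$ is
\begin{equation}
G(\kk)(\tau)\ceq\lim_{M\to\infty}\lim_{N\to\infty}
\sum_{\substack{0\prec\lambda_1\prec\dots\prec\lambda_r\\ \lambda_j=m_j\tau+n_j,\ |m_j|<M,\ |n_j|<N}}
\frac{1}{\lambda_1^{k_1}\cdots\lambda_r^{k_r}}.
\end{equation}
It is a power series in $q=e^{2\pi i\tau}$ whose constant term is the multiple zeta value
$$\zeta(\kk)\ceq\sum_{0<n_1<\dots<n_r}n_1^{-k_1}\cdots n_r^{-k_r}.$$
These series go back to the work of Gangl, Kaneko, and Zagier \cite{GKZ06} on the relations among double zeta values produced by cusp forms.

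Let $\E_k$ be the $\QQ$-span of the $G(\kk)$ of weight $k$, with $\E_0=\QQ$, and put $\E\ceq\sum_k\E_k$. We rely on the following facts.

\begin{thm}[{\cite[Main Theorems A and B]{BK26}, \cite[Main Theorem D]{BKM26}}]\label{thm:BK}
The space $\E=\bigoplus_k\E_k$ is a graded $\QQ$-algebra, and $\E\otimes_\QQ\CC$ embeds into the ring of holomorphic functions on $\HH$. The derivation $D\ceq2\pi i\,\frac{d}{d\tau}$ maps $\E_k$ to $\E_{k+2}$. There is a derivation $\delta$ of $\E$ of degree $-2$ which preserves $\QQ[G(2),G(4),G(6)]$, such that $[\delta,D]$ is multiplication by $k$ on $\E_k$.
\end{thm}

For $f=\sum_na_nq^n$ and an integer $k$, put
$$f^{\flat_k}\ceq(-1)^k\sum_n\overline{a_n}\,q^n\qquad\text{and}\qquad\sigma_k(f)\ceq f-f^{\flat_k}.$$
Yu \cite[Theorem 1.5]{Yu26} expressed the failure of modularity of an admissible series $f$ as a sum of translates of $\sigma_k(f)$. Kina \cite{Kin26} studied the functions obeying this law, with the aim of characterizing multiple Eisenstein series. One consequence of the law is the following.

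\begin{thm}[{\cite[Theorem 1.1]{Yu26}}]\label{thm:Yu}
A complex linear combination of admissible multiple Eisenstein series of weight $k$ with real Fourier coefficients is a modular form.
\end{thm}

Once non-admissible indices are allowed, real coefficients no longer force even quasimodularity. Yu gave an example in weight $8$ and asked for a description of the algebra of all series with rational coefficients \cite[Remark 1.2]{Yu26}. This algebra is our subject.

\begin{definition}
For $k\ge0$, set
$$\R_k\ceq\E_k\cap(2\pi i)^k\QQ[[q]]\qquad\text{and}\qquad\Cu_k\ceq\E_k\cap(2\pi i)^kq\,\QQ[[q]].$$
Put $\R\ceq\bigoplus_k\R_k$ and $\Cu\ceq\bigoplus_k\Cu_k$. We call the elements of $\R$ rational multiple Eisenstein series, and those of $\Cu$ multiple cusp forms.
\end{definition}

The algebra $\R$ is stable under $D$. Its ideal $\Cu$ contains $(2\pi i)^k$ times every cusp form of weight $k$ for $\mathrm{SL}_2(\ZZ)$ with rational coefficients, and it contains $DG(k)$ for all $k\ge2$.

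Let $\Hm$ be the algebra of motivic multiple zeta values $\zm(\kk)$, and let $U$ be the prounipotent radical of the de Rham Galois group of mixed Tate motives over $\ZZ$. We fix a set $\Ly$ of indices with entries in $\{2,3\}$ such that $\Hm$ is the polynomial ring in $\zm(2)$ and the $\zm(\ell)$, $\ell\in\Ly$. By \cite[Section 8]{Br12}, one may take the Lyndon words other than $(2)$ for the order $3<2$:
$$\Ly=\{(3),\ (3,2),\ (3,2,2),\ (3,3,2),\ \dots\}.$$

The definitions of $\E$, $\R$, and $\Cu$ involve only lattice sums and their Fourier coefficients. Our results show that they nevertheless recover both $\Hm$ and $U$. The first one answers Yu's question.

\begin{thm}\label{thm:A}
The group $U$ acts on the algebra $\E$, and the following hold.
\begin{enumerate}
\item The ring of invariants is $\R$.
\item The elements of $\E_k\otimes\CC$ with real Fourier coefficients form the space $(2\pi i)^{-k}\R_k\otimes\RR$. Those with rational Fourier coefficients form the space $(2\pi i)^{-k}\R_k$.
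\item $\E$ is the polynomial ring over $\R$ in the series $G(\ell)$, $\ell\in\Ly$.
\end{enumerate}
\end{thm}

The second one extends the link between cusp forms and relations from depth two to all depths, and shows that it accounts for every motivic relation.

\begin{thm}\label{thm:B}
The assignment $G(\kk)\mapsto\zm(\kk)$ is well-defined, and it induces an isomorphism of graded algebras
$$\E/\Cu\E\ \xrightarrow{\ \sim\ }\ \Hm.$$
Thus, for rational numbers $c_\kk$, the relation $\sum c_\kk\zm(\kk)=0$ holds if and only if $\sum c_\kk G(\kk)$ lies in the ideal generated by the multiple cusp forms.
\end{thm}

The third one realizes $U$ as a differential Galois group.

\begin{thm}\label{thm:C}
Every element of $\E$ satisfies a nonzero homogeneous linear differential equation with coefficients in $\R$, all of whose solutions lie in $\E\otimes\CC$. For every commutative $\QQ$-algebra $C$, the group of $(\R\otimes C)$-algebra automorphisms of $\E\otimes C$ which commute with $D$ is isomorphic to $U(C)$.
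\end{thm}

By the recently proved Deligne--Drinfeld conjecture \cite{OAI26,Wil26,Hir26}, the group $U$ is the Grothendieck--Teichm\"uller group $\mathrm{GRT}_1$. We do not use this in the proofs.

The main point is that Yu's operation $\flat_k$ is the action of a single element of $U(\RR)$, and that this element and the weight grading together generate $U$. Up to conventions, it is the element which defines single-valued multiple zeta values \cite{Br14}. Our inputs are Theorem~\ref{thm:BK}, the Fourier expansion of Bachmann and Tasaka \cite{BT18}, and Brown's theorem \cite{Br12}.

Two earlier works are close to ours. Bachmann \cite{Ba26} combined \cite{BT18} with the motivic form of Zagier's formula to prove that one particular family of series has rational coefficients. The idea of inserting motivic values into the Fourier expansion is found there. Bachmann and Burmester \cite{BB26} constructed a coaction of a larger Hopf algebra on formal multiple Eisenstein series, and left open whether it descends to $\E$.

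We construct the action of $U$ in Section~\ref{sec:action} and prove the three theorems in Section~\ref{sec:structure}. There we also show that the $G(\ell)$ satisfy no algebraic differential equation over the quasimodular forms, and we extend Theorem~\ref{thm:A}(3) to Kina's ring. This reduces Kina's characterization problem to the functions killed by $\sigma_k$, but does not settle it. No transcendence conjecture is assumed anywhere.

\section*{Use of AI}
This paper was written by an AI model. No proof depends on a computer calculation.

\section{The Motivic Galois Action on $\E$}\label{sec:action}

\subsection{Basic Properties of the Coproduct}

Tensor products are over $\QQ$ unless indicated otherwise. Let $\I$ be Goncharov's graded Hopf algebra of formal iterated integrals $I(a_0;a_1,\dots,a_n;a_{n+1})$ with $a_j\in\{0,1\}$, taken modulo $I(0;0;1)$; see \cite{Gon05,BT18}. Such a symbol has weight $n$. It equals $1$ if $n=0$, and it vanishes if $n\ge1$ and either $a_0=a_{n+1}$ or $a_1=\dots=a_n=0$. The coproduct sends it to
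\begin{equation}\label{eq:coproduct}
\sum_{0=i_0<i_1<\dots<i_{m+1}=n+1}\ \prod_{p=0}^{m}I(a_{i_p};a_{i_p+1},\dots,a_{i_{p+1}-1};a_{i_{p+1}})\otimes I(a_0;a_{i_1},\dots,a_{i_m};a_{n+1}).
\end{equation}
A basis of $\I$ is given by
$$I(k_1,\dots,k_r)\ceq I(0;1,\{0\}^{k_1-1},\dots,1,\{0\}^{k_r-1};1)\qquad(r\ge0,\ k_j\ge1).$$
Let $\Wd\subseteq\I$ be the span of the basis elements with all $k_j\ge2$. We regard $G$ as the surjective linear map $\Wd\to\E$ given by $I(\kk)\mapsto G(\kk)$ and $1\mapsto1$.

For linear maps $\phi,\psi$ from $\I$ to a commutative algebra, write $\phi\star\psi$ for their convolution. Thus $(\phi\star\psi)(w)=\sum\phi(w')\psi(w'')$ if $\Delta w=\sum w'\otimes w''$. Let $\zeta:\I\to\RR$ be the algebra homomorphism given by the shuffle regularized multiple zeta values, so that $\zeta(I(\kk))=\zeta(\kk)$ and $\zeta(I(1))=0$. Define a linear map $g:\I\to\CC[[q]]$ by $g(1)=1$ and
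$$g(I(k_1,\dots,k_r))\ceq\sum_{\substack{0<m_1<\dots<m_r\\ n_1,\dots,n_r>0}}\ \prod_{j=1}^r\frac{(-2\pi i)^{k_j}}{(k_j-1)!}\,n_j^{k_j-1}q^{m_jn_j}.$$

\begin{thm}[{\cite[Theorem 1.1]{BT18}}]\label{thm:BT}
On $\Wd$, we have $G=\zeta\star g$.
\end{thm}

\begin{thm}[{\cite{Br12}, building on \cite{DG05,Gon05}}]\label{thm:Brown}
The map $\zeta$ factors as $\per\circ\zm$, where $\zm:\I\to\Hm$ is a surjective homomorphism of graded algebras and $\per:\Hm\to\RR$ is the period homomorphism. Moreover, the following hold.
\begin{enumerate}
\item $\A\ceq\Hm/\zm(2)\Hm$ is a quotient Hopf algebra of $\I$, and $U=\operatorname{Spec}\A$. Formula \eqref{eq:coproduct} induces a coaction $\Hm\to\A\otimes\Hm$.
\item The graded Lie algebra $\uu=\bigoplus_n\uu_n$ of $U$ is free on elements $\xi_n\in\uu_n$, $n=3,5,7,\dots$, with $\xi_n(I(n))=1$.
\item There is an isomorphism of graded comodule algebras $\Hm\cong\A\otimes\QQ[\zm(2)]$, with trivial coaction on the second factor.
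\item The $\zm(\kk)$ with entries in $\{2,3\}$ form a basis of $\Hm$.
\end{enumerate}
\end{thm}

By a graded comodule we mean a space $V=\bigoplus_{k\ge0}V_k$ with a weight-preserving coaction $\Delta:V\to\A\otimes V$. For a linear functional $\phi$ on $\A$, put $v\cdot\phi\ceq(\phi\otimes\id)\Delta v$. This defines right actions of $U$ and $\uu$, and $\uu_n$ lowers the weight by $n$. Since $\A$ is the graded dual of the enveloping algebra of $\uu$, every such action of $\uu$ comes from a unique coaction. If $V$ is an algebra, then $\Delta$ is multiplicative exactly when $\uu$ acts by derivations. For $V=\I$ and any linear map $\psi$ on $\I$, we have
\begin{equation}\label{eq:shift}
\psi(w\cdot\phi)=(\phi\star\psi)(w).
\end{equation}

\begin{lem}\label{lem:subcomodule}
We have $\Delta(\Wd)\subseteq\I\otimes\Wd$. In particular, $\Wd$ is a graded comodule. Moreover, each $I(n)$ is primitive.
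\end{lem}

\begin{proof}
The basis elements of $\Wd$ correspond to the sequences with $a_0=0$, $a_1=a_{n+1}=1$, and no two adjacent entries equal to $1$. In a nonzero term of \eqref{eq:coproduct}, the equality $a_{i_p}=a_{i_{p+1}}$ forces $i_{p+1}=i_p+1$. Therefore the subsequence $(a_{i_0},\dots,a_{i_{m+1}})$ has the same three properties.

Now consider a nonzero term of $\Delta I(n)$ with $m\ge1$. By the above, $i_1=1$. Every remaining factor of the product has only zeros as inner entries, so it vanishes unless it has weight $0$. Hence $m=n$.
\end{proof}

For a linear map $\phi$ on $\I$, define $\phi^-$ by $\phi^-(w)\ceq(-1)^k\phi(w)$ for $w$ of weight $k$. Then $(\phi\star\psi)^-=\phi^-\star\psi^-$.

\begin{lem}\label{lem:s}
There is an element $s\in U(\RR)$ with $s\star\zeta=\zeta^-$. If we write $\log s=\sum_n\eta_n$ with $\eta_n\in\uu_n\otimes\RR$, then $\eta_3,\eta_5,\eta_7,\dots$ freely generate $\uu\otimes\RR$.
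\end{lem}

\begin{proof}
Identify $\Hm$ with $\A\otimes\QQ[\zm(2)]$, and let $e$ be the counit of $\A$. Put $u(a)\ceq\per(a\otimes1)$ and $\beta(a\otimes p)\ceq e(a)\per(1\otimes p)$. Then $u\in U(\RR)$ and $\zeta=u\star\beta$. Since $\beta$ vanishes in odd weight, we have $\zeta^-=u^-\star\beta$. Thus $s\ceq u^-\star u^{-1}$ lies in $U(\RR)$ and satisfies $s\star\zeta=\zeta^-$.

Evaluate this identity at the primitive element $I(n)$, with $n\ge3$ odd. We obtain
$$\eta_n(I(n))=s(I(n))=-2\zeta(n)\ne0.$$
Commutators vanish on primitive elements, so $\eta_n\equiv-2\zeta(n)\xi_n$ modulo $[\uu,\uu]\otimes\RR$. The last assertion follows from Theorem~\ref{thm:Brown}(2).
\end{proof}

\begin{lem}\label{lem:generic}
Let $V$ be a graded comodule. A graded subspace of $V\otimes\RR$ which is stable under $s$ is stable under $U$. A homogeneous vector which is fixed by $s$ is fixed by $U$.
\end{lem}

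\begin{proof}
The operator $s-1$ lowers the weight, so on any given vector $\log s$ acts as a polynomial in $s-1$ without constant term. If $v$ is homogeneous, then the vectors $v\cdot\eta_n$ are the homogeneous components of $v\cdot\log s$. Hence they lie in the given subspace in the first case, and they vanish in the second. Now apply Lemma~\ref{lem:s}.
\end{proof}

To treat the powers of $2\pi i$, we put
$$\Pm\ceq\Hm[L]/(L^2+24\zm(2))\cong\A\otimes\QQ[L],$$
where $L$ has weight $1$, is fixed by $U$, and has period $\per(L)=2\pi i$. The invariants of $\Pm$ of weight $k$ are $\QQ L^k$.

\begin{lem}\label{lem:period}
A graded $U$-stable subspace of $\Pm\otimes\RR$ on which the $\RR$-linear extension of $\per$ vanishes is zero.
\end{lem}

\begin{proof}
Otherwise, take a nonzero homogeneous element of least weight $k$ in this subspace. It is killed by $\uu$, so it is a nonzero multiple of $L^k$. Its period is then nonzero, a contradiction.
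\end{proof}

\subsection{Properties of $\Hm$ Extending to $\E$}

We next transfer the motivic structure to $\E$, in three steps.
\begin{itemize}
\item The operation $\flat_k$ is the action of $s$ (Theorem~\ref{thm:flat}).
\item The action of $U$ on $\Wd$ descends to $\E$ (Theorem~\ref{thm:action}).
\item All Fourier coefficients lift to $U$-equivariant maps $\E\to\Pm$ (Theorem~\ref{thm:fourier}).
\end{itemize}

\begin{thm}\label{thm:flat}
For $w\in\Wd\otimes\RR$ of weight $k$, we have $G(w)^{\flat_k}=G(w\cdot s)$.
\end{thm}

\begin{proof}
Write $\Delta w=\sum w'\otimes w''$ with homogeneous factors. By Theorem~\ref{thm:BT}, $G(w)=\sum\zeta(w')g(w'')$. If $w'$ has weight $j$, then $\zeta(w')$ is real and $g(w'')\in(2\pi i)^{k-j}\RR[[q]]$. Hence $\flat_k$ multiplies this term by $(-1)^k(-1)^{k-j}=(-1)^j$. Using Lemma~\ref{lem:s} and \eqref{eq:shift}, we get
$$G(w)^{\flat_k}=(\zeta^-\star g)(w)=(s\star\zeta\star g)(w)=(\zeta\star g)(w\cdot s).$$
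Since $w\cdot s\in\Wd\otimes\RR$ by Lemma~\ref{lem:subcomodule}, the last expression is $G(w\cdot s)$.
\end{proof}

\begin{thm}\label{thm:action}
There is a unique coaction $\Delta:\E\to\A\otimes\E$ for which $G$ is a map of graded comodules. It is an algebra homomorphism, and $\Delta\circ D=(\id\otimes D)\circ\Delta$.
\end{thm}

\begin{proof}
Let $N$ be the kernel of $G:\Wd\to\E$. By Theorem~\ref{thm:BK}, $N$ is graded, and $N\otimes\RR$ consists of all $w\in\Wd\otimes\RR$ for which the function $G(w)$ vanishes. If $w\in N$ has weight $k$, then Theorem~\ref{thm:flat} gives
$$G(w\cdot s)=G(w)^{\flat_k}=0.$$
Thus $N\otimes\RR$ is stable under $s$. By Lemma~\ref{lem:generic}, it is stable under $U$. Therefore $N$ is a subcomodule, and the coaction descends to $\E$.

On $\E_k\otimes\RR$, the element $s$ acts as $\flat_k$. We have
$$(fh)^{\flat_{k+l}}=f^{\flat_k}h^{\flat_l}\qquad\text{and}\qquad(Df)^{\flat_{k+2}}=D(f^{\flat_k}),$$
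the latter because $D=-4\pi^2q\frac{d}{dq}$. Hence $s$ acts as a locally unipotent algebra automorphism of $\E\otimes\RR$ which commutes with $D$. Its logarithm is a derivation commuting with $D$. The product and $D$ are homogeneous, so the same holds for each component $\eta_n$. By Lemma~\ref{lem:s}, it holds for every element of $\uu$. This proves the remaining assertions.
\end{proof}

\begin{thm}\label{thm:fourier}
There are maps of graded comodules $\am_n:\E\to\Pm$, $n\ge0$, such that
$$f=\sum_{n\ge0}\per(\am_n(f))\,q^n\quad(f\in\E)\qquad\text{and}\qquad\am_0(G(\kk))=\zm(\kk).$$
The map $f\mapsto\sum_n\am_n(f)q^n$ is an algebra homomorphism $\E\to\Pm[[q]]$.
\end{thm}

\begin{proof}
For $w\in\I$ of weight $k$, put $g^{\mathfrak m}(w)\ceq L^k(2\pi i)^{-k}g(w)\in L^k\QQ[[q]]$. Let $\alpha_n:\Wd\to\Pm$ be the coefficient of $q^n$ in $\zm\star g^{\mathfrak m}$. This map preserves the weight. It is a comodule map by the coassociativity of \eqref{eq:coproduct} and the invariance of $L$. By Theorem~\ref{thm:BT}, $\per(\alpha_n(w))$ is the $n$-th Fourier coefficient of $G(w)$. Also, $\alpha_0=\zm$.

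By Theorem~\ref{thm:action}, $\alpha_n(\ker G)$ is a graded subcomodule of $\Pm$, and $\per$ vanishes on it. It is zero by Lemma~\ref{lem:period}. Hence $\alpha_n$ factors through a map $\am_n$ on $\E$.

Finally, consider the map $\E\otimes\E\to\Pm$ given by
$$f\otimes h\longmapsto\am_n(fh)-\sum_{j=0}^n\am_j(f)\am_{n-j}(h).$$
It is a map of graded comodules, since the coactions on $\E$ and $\Pm$ are multiplicative. Its image is killed by $\per$, so Lemma~\ref{lem:period} shows that it vanishes.
\end{proof}

\section{The Structure of $\E$ over $\R$}\label{sec:structure}

For a graded comodule $V$, let $\Delta_n:V\to\A_n\otimes V$ be the component of $\Delta$ whose first factor has weight $n$. The classes of the $\zm(\ell)$, $\ell\in\Ly$, freely generate the commutative algebra $\A$. Let
$$\iota:\A\longrightarrow\E$$
be the homomorphism of graded algebras which sends the class of $\zm(\ell)$ to $G(\ell)$.

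For $f\in\E_n$, formula \eqref{eq:coproduct} gives $\Delta_n(f)=[\am_0(f)]\otimes1$, where $[\,\cdot\,]$ denotes the class in $\A$. Since $\am_0$ is multiplicative, it follows that
\begin{equation}\label{eq:top}
\Delta_n(\iota(a))=a\otimes1\qquad(a\in\A_n).
\end{equation}
The next lemma is a version of a classical argument of Milnor and Moore \cite[Section 4]{MM65}.

\begin{lem}\label{lem:split}
Let $B$ be a commutative graded comodule algebra over $\QQ$ or $\RR$, and let $\iota:\A\to B$ be a homomorphism of graded algebras satisfying \eqref{eq:top}. Then
$$\A\otimes B^U\longrightarrow B,\qquad a\otimes r\longmapsto\iota(a)r,$$
is an isomorphism of algebras.
\end{lem}

\begin{proof}
Let $F_n$ be the set of $b\in B$ with $\Delta_m(b)=0$ for all $m>n$. This is an increasing filtration with $F_{-1}=0$. It is exhaustive because $B_n\subseteq F_n$.

Let $b\in F_n$ and $m>0$. By coassociativity, $(\id\otimes\Delta_m)\Delta_n(b)$ is obtained from $\Delta_{n+m}(b)=0$ by applying a component of the coproduct of $\A$. Hence $\Delta_n(b)\in\A_n\otimes B^U$, and we get an injection
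$$\Delta_n:F_n/F_{n-1}\longrightarrow\A_n\otimes B^U.$$
For $a\in\A_n$ and $r\in B^U$, we have $\iota(a)r\in F_n$ and $\Delta_n(\iota(a)r)=a\otimes r$. Thus the map in the statement induces a bijection $\A_n\otimes B^U\to F_n/F_{n-1}$ for every $n$. It is therefore bijective.
\end{proof}

\subsection{Real and rational Fourier coefficients}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
(1) Let $f\in\E_k$ be invariant. Then each $\am_n(f)$ is an invariant of weight $k$, so it lies in $\QQ L^k$. Taking periods gives $f\in\R_k$. Conversely, if $f\in\R_k$, then $f\cdot s=f^{\flat_k}=f$. By Lemma~\ref{lem:generic}, $f$ is invariant.

(2) Suppose that $F\in\E_k\otimes\CC$ has real Fourier coefficients. Then $f\ceq(2\pi i)^kF$ satisfies $f^{\flat_k}=f$. Write $f=f_1+if_2$ with $f_1,f_2\in\E_k\otimes\RR$. Since $\flat_k$ is antilinear, we have
$$f_1+if_2=f_1\cdot s-i\,(f_2\cdot s).$$
By Theorem~\ref{thm:BK}, this means $f_1\cdot s=f_1$ and $f_2\cdot s=-f_2$. As $s$ is unipotent, $f_2=0$. By Lemma~\ref{lem:generic} and (1), $f_1\in\R_k\otimes\RR$. The reverse inclusion is clear.

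If the coefficients of $F$ are rational, write $F=\sum_jc_j(2\pi i)^{-k}r_j$ with $c_j\in\RR$ and $r_j\in\R_k$. Applying a $\QQ$-linear projection $\RR\to\QQ$ to each Fourier coefficient, we see that the $c_j$ may be taken in $\QQ$.

(3) Apply Lemma~\ref{lem:split} to $B=\E$, and use (1).
\end{proof}

\begin{remark}
For homogeneous $w\in\Wd$, we obtain the criterion
$$G(w)\in\R\quad\Longleftrightarrow\quad G(w\cdot\xi_n)=0\ \text{ for all odd }n\ge3.$$
The elements $w\cdot\xi_n$ have smaller weight and are computed by \eqref{eq:coproduct}. Part (3) also identifies $\R$ with the quotient of $\E$ by the ideal generated by the $G(\ell)$, $\ell\in\Ly$.
\end{remark}

\subsection{Multiple cusp forms and motivic relations}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
By Theorem~\ref{thm:fourier}, the assignment in question is the homomorphism $\am_0:\E\to\Hm$. It maps $\R$ into $\Hm^U=\QQ[\zm(2)]$, and it maps $\R$ onto this ring because $G(2)\in\R$. The period map is injective on each graded piece of $\QQ[\zm(2)]$. Hence the kernel of $\am_0$ on $\R_k$ is $\Cu_k$.

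By Theorem~\ref{thm:A}(3) and the choice of $\Ly$, the map $\am_0$ is a homomorphism of polynomial rings
$$\R[\,G(\ell)\mid\ell\in\Ly\,]\longrightarrow\QQ[\zm(2)][\,\zm(\ell)\mid\ell\in\Ly\,].$$
It matches the variables and reduces the coefficients modulo $\Cu$. It is therefore surjective, with kernel $\Cu\E$.
\end{proof}

For example, the kernel in weight $5$ is spanned by $DG(3)$, since $\dim\E_5\le3$ and $\dim\Hm_5=2$. Euler's evaluation of $\zeta(3,2)$ is the constant term of the identity
$$G(3,2)=\frac92G(5)-2G(2)G(3)-\frac12DG(3),$$
where the last coefficient is found by comparing the coefficients of $q$.

\begin{cor}\label{cor:zagier}
The following hold.
\begin{enumerate}
\item The graded algebra $\E/\Cu\E$ has the Hilbert series $1/(1-X^2-X^3)$ which Zagier predicted for multiple zeta values.
\item The space $\Cu\E\otimes\RR$ is the largest graded subspace of $\E\otimes\RR$ which consists of functions vanishing at $i\infty$ and is stable under complex conjugation of Fourier coefficients.
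\item The period conjecture for multiple zeta values, that is, the injectivity of $\per:\Hm\to\RR$, holds if and only if every element of $\E$ vanishing at $i\infty$ lies in $\Cu\E$.
\end{enumerate}
\end{cor}

\begin{proof}
Part (1) follows from Theorem~\ref{thm:B} and Theorem~\ref{thm:Brown}(4). Part (3) follows from Theorem~\ref{thm:B} and the equality $f(i\infty)=\per(\am_0(f))$.

For (2), note that a graded subspace is stable under conjugation if and only if it is stable under $s$, and hence if and only if it is stable under $U$. Thus $\Cu\E\otimes\RR=(\ker\am_0)\otimes\RR$ has the stated properties. If $V$ has them too, then $\am_0(V)=0$ by Lemma~\ref{lem:period}.
\end{proof}

\subsection{The differential Galois group}

\begin{lem}\label{lem:torsor}
The map
$$\Theta:\E\otimes_\R\E\longrightarrow\A\otimes\E,\qquad f\otimes h\longmapsto\Delta(f)(1\otimes h),$$
is an isomorphism of algebras. It carries $D\otimes\id+\id\otimes D$ to $\id\otimes D$.
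\end{lem}

\begin{proof}
By Theorems~\ref{thm:action} and \ref{thm:A}(1), $\Theta$ is a well-defined homomorphism compatible with the derivations. Regard both sides as $\E$-modules through the second factor, and let $a$ run over a homogeneous basis of $\A$. The elements $\iota(a)\otimes1$ form a basis of the source by Lemma~\ref{lem:split}. For $a\in\A_n$, \eqref{eq:top} gives
$$\Theta(\iota(a)\otimes1)\in a\otimes1+\bigoplus_{m<n}\A_m\otimes\E.$$
Hence the matrix of $\Theta$ is unitriangular.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $0\ne f\in\E$, and let $f_1,\dots,f_n$ be a $\QQ$-basis of the finite-dimensional subcomodule generated by $f$. These functions are linearly independent over $\CC$ by Theorem~\ref{thm:BK}. Expand the Wronskian of $f_1,\dots,f_n,y$ with respect to $D$ as
$$r_nD^ny+\dots+r_1Dy+r_0y.$$
Then $r_n\ne0$, and the solutions of this equation are the complex linear combinations of the $f_j$. Each $r_m$ is, up to sign, an $n\times n$ minor of the matrix $(D^pf_j)$, where $0\le p\le n$. The group $U$ commutes with $D$ and acts on the span of the $f_j$ with determinant $1$. Hence $r_m\in\E^U=\R$.

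By Theorems~\ref{thm:action} and \ref{thm:A}(1), each $u\in U(C)$ gives an automorphism $f\mapsto f\cdot u$ of the required kind. By \eqref{eq:top}, the component of weight $0$ of $\iota(a)\cdot u$ is $u(a)$. Thus the automorphism determines $u$.

Conversely, let $\varphi$ be an automorphism of the required kind. By Lemma~\ref{lem:torsor}, there is an algebra homomorphism
$$\psi:\A\otimes\E\longrightarrow\E\otimes C,\qquad\psi(\Theta(f\otimes h))=\varphi(f)h.$$
It satisfies $\psi(1\otimes h)=h$ and $\psi\circ(\id\otimes D)=D\circ\psi$. By Theorem~\ref{thm:BK}, the only constant functions in $\E$ are the rational ones, so the kernel of $D$ on $\E\otimes C$ is $C$. Therefore $u(a)\ceq\psi(a\otimes1)$ defines an element $u\in U(C)$, and
$$\varphi(f)=\psi(\Delta f)=f\cdot u.$$
Since the action is a right action, the desired isomorphism sends $u$ to $f\mapsto f\cdot u^{-1}$.
\end{proof}

The quasimodular forms cannot take the place of $\R$ in Theorem~\ref{thm:C}, even if nonlinear equations are allowed.

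\begin{thm}\label{thm:independent}
The functions $D^mG(\ell)$, for $\ell\in\Ly$ and $m\ge0$, are algebraically independent over $\CC[G(2),G(4),G(6)]$.
\end{thm}

\begin{proof}
The classes of the $\zm(\ell)$ form a basis of the indecomposables of $\A$. Let $\partial_\ell$, $\ell\in\Ly$, be the derivations of $\E$ given by the dual basis of $\uu$. Put
$$\partial_{\ell,0}\ceq\partial_\ell\qquad\text{and}\qquad\partial_{\ell,n}\ceq[\delta,\partial_{\ell,n-1}]\quad(n\ge1).$$
These derivations kill $G(2)$, $G(4)$, and $G(6)$, and $\partial_{\ell,n}$ lowers the weight by $\wt(\ell)+2n$. From $[D,\partial_\ell]=0$ and Theorem~\ref{thm:BK}, induction on $n$ gives
\begin{equation}\label{eq:verma}
[D,\partial_{\ell,n}]=n(\wt(\ell)+n-1)\,\partial_{\ell,n-1}\qquad(n\ge1).
\end{equation}

Fix $K$, and consider the square matrix with entries $\partial_{\ell,n}D^mG(\ell')$, where $\wt(\ell)+2n\le K$ and $\wt(\ell')+2m\le K$. An entry vanishes if $\wt(\ell)+2n>\wt(\ell')+2m$. Suppose that these two numbers are equal. Since $\E$ has no elements of negative weight, repeated use of \eqref{eq:verma} shows that the entry vanishes for $m>n$. For $m=n$, it is a nonzero rational multiple of $\partial_\ell G(\ell')$, which is $1$ if $\ell=\ell'$ and $0$ otherwise.

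The determinant is therefore a nonzero rational number. The Jacobian criterion in the domain $\E\otimes\CC$ completes the proof.
\end{proof}

\subsection{Yu transformation forms}

Let $\tEY$ be the real algebra generated by $G(2)$ and the Yu transformation forms of \cite{Kin26}. The latter are the $1$-periodic holomorphic functions, holomorphic at $i\infty$, which obey Yu's law and for which $\sigma_k(f)$ is a polynomial of lower weight in $G(2)$ and such forms. We need the following facts from \cite[Theorem 1.4, Lemma 2.5, Section 3.3]{Kin26}. The algebra $\tEY=\bigoplus_{k\ge0}\tEY_k$ is graded, and
\begin{equation}\label{eq:kina}
\E_k\otimes\RR\subseteq\tEY_k,\qquad\sigma_k(\tEY_k)\subseteq\bigoplus_{j\le k-3}\tEY_j.
\end{equation}
Put $\R^Y_k\ceq\{f\in\tEY_k\mid\sigma_k(f)=0\}$ and $\R^Y\ceq\bigoplus_k\R^Y_k$.

\begin{thm}\label{thm:Yu-forms}
The algebra $\tEY$ is the polynomial ring over $\R^Y$ in the series $G(\ell)$, $\ell\in\Ly$. An element of $\tEY$ lies in $\E\otimes\RR$ if and only if all its coefficients as such a polynomial lie in $\R\otimes\RR$.
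\end{thm}

\begin{proof}
Let $t$ and $\epsilon$ be the $\RR$-linear operators on $\tEY$ which act on $\tEY_k$ as $\flat_k$ and as $(-1)^k$, respectively. By \eqref{eq:kina}, $t$ is a locally unipotent algebra automorphism. The operator $t\epsilon$ conjugates the Fourier coefficients, so it is an involution. Hence $\epsilon(\log t)\epsilon=-\log t$. Together with \eqref{eq:kina}, this shows that
$$\log t=\eta^Y_3+\eta^Y_5+\eta^Y_7+\cdots,$$
where $\eta^Y_n$ is a derivation of degree $-n$.

By the freeness in Lemma~\ref{lem:s}, we may let $\eta_n$ act as $\eta^Y_n$ for odd $n\ge3$. This makes $\tEY$ a graded comodule algebra with invariants $\R^Y$. By Theorem~\ref{thm:flat}, the coaction extends the one on $\E\otimes\RR$, so \eqref{eq:top} remains valid. Lemma~\ref{lem:split} gives the first assertion. The second follows by comparison with Theorem~\ref{thm:A}(3).
\end{proof}

\subsection{The dimension formula for $\R_k$}

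We use the series
$$O(X)\ceq\frac{X^3}{1-X^2},\qquad M(X)\ceq\frac{1}{(1-X^4)(1-X^6)},\qquad S(X)\ceq X^{12}M(X).$$

\begin{cor}\label{cor:dimension}
We have
\begin{align*}
\sum_{k\ge0}\dim_\QQ\R_k\,X^k&=(1-O(X))\sum_{k\ge0}\dim_\QQ\E_k\,X^k,\\
\sum_{k\ge0}\dim_\RR\R^Y_k\,X^k&=\frac{(1-O(X))(M(X)-S(X))}{1-X^2-O(X)}.
\end{align*}
\end{cor}

\begin{proof}
By Theorem~\ref{thm:Brown}(2), the Hilbert series of $\A$ is $1/(1-O(X))$. By \cite[Corollary 3.11]{Kin26}, that of $\tEY$ is $(M(X)-S(X))/(1-X^2-O(X))$. Now use Theorems~\ref{thm:A}(3) and \ref{thm:Yu-forms}.
\end{proof}

Thus the dimensions of $\R_k$ and those of $\E_k$ determine each other. For the latter there is the following prediction, which we do not prove here.

\begin{conj}[{\cite{Oko14}; see \cite[Conjecture 1.2]{BKM26}}]\label{conj:dimension}
We have
$$\sum_{k\ge0}\dim\E_k\,X^k=\frac{M(X)}{1-X^2-O(X)+2S(X)}.$$
\end{conj}

Table~\ref{tab:dimensions} lists the resulting values, where $\widetilde M_k$ is the space of quasimodular forms of weight $k$. In weight $8$, they agree with the observation in \cite[Remark 1.2]{Yu26} that there is exactly one rational series beyond the quasimodular forms.

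\begin{table}[htbp]
\centering
\renewcommand{\arraystretch}{1.3}
\[
\begin{array}{c|*{15}{c}}
\hline
\text{weight }k&2&3&4&5&6&7&8&9&10&11&12&13&14&15&16\\ \hline
\dim(\E/\Cu\E)_k&1&1&1&2&2&3&4&5&7&9&12&16&21&28&37\\
\dim\widetilde M_k&1&0&2&0&3&0&4&0&5&0&7&0&8&0&10\\
\text{(Conj.) }\dim\R_k&1&0&2&1&3&3&5&7&10&15&21&32&46&68&100\\
\dim\R^Y_k&1&0&2&1&3&3&5&7&10&15&22&32&49&70&108\\ \hline
\end{array}
\]
\caption{Dimensions up to weight $16$. Only the row for $\R_k$ uses Conjecture~\ref{conj:dimension}.}
\label{tab:dimensions}
\end{table}

Theorem~\ref{thm:Yu-forms} gives an arithmetic condition which a Yu transformation form must satisfy in order to lie in $\E\otimes\RR$. Each homogeneous coefficient of its expansion in the $G(\ell)$, say of weight $j$, must be a real linear combination of elements of $\R^Y_j\cap(2\pi i)^j\QQ[[q]]$. This condition would also be sufficient if $\R^Y_j\cap(2\pi i)^j\QQ[[q]]=\R_j$ for all $j$. We leave this equality as an open question.

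\end{document}
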